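\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\SL}{\mathsf{SL}}
\DeclareMathOperator{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\PGL}{\mathsf{PGL}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fl}{Fl}
\newcommand{\Gsf}{\mathsf{G}}
\newcommand{\Psf}{\mathsf{P}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\abs}[1]{\left|#1\right|}
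\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[The Ehrenpreis conjecture with cusps]{Type-preserving deformations into lattices: the Ehrenpreis conjecture with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ehrenpreis conjecture, geometrically finite groups, relatively Anosov representations, ideal triangulations, lattices}
\subjclass[2020]{Primary 20H10; Secondary 22E40, 30F60, 57K20}

\begin{abstract}
We prove the Ehrenpreis conjecture for surfaces with cusps: for every $\epsilon>0$, any two non-compact hyperbolic surfaces of finite area have finite covers which are $(1+\epsilon)$-bilipschitz. Together with the theorem of Kahn and Markovic for closed surfaces, this determines when a relatively Anosov subgroup of $\PSL(2,\Rb)$ can be moved into a given lattice by arbitrarily small type-preserving deformations of finite-index subgroups. The proof constructs finite covers with an ideal triangulation whose lambda lengths are all close to one.
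\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Anosov representations of Labourie~\cite{Lab06} and Guichard--Wienhard~\cite{GW12} are the higher-rank counterparts of convex cocompact Kleinian groups. Relatively Anosov representations~\cite{KL23,Zhu21} allow cusps, and play the part of geometrically finite groups. Zhu and Zimmer~\cite{ZZ22a}, extending work of Canary--Zhang--Zimmer~\cite{CZZ22} on Fuchsian groups, proved that they are stable under small deformations which preserve the conjugacy class of each peripheral representation.

The deformation space grows when one passes to subgroups of finite index, so one may hope that a small deformation of some such subgroup lies in a prescribed lattice. In the absence of cusps a great deal is known. Bowen~\cite{Bow09} carried this out for free groups and cocompact lattices. Kahn and Markovic~\cite{KM15} did so for two cocompact lattices in $\PSL(2,\Rb)$, which proved a conjecture of Ehrenpreis~\cite{Ehr70} for closed surfaces. For related constructions of closed surface groups in lattices, see~\cite{KW21,KLM24,LY26}.

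When the group being deformed has cusps, every peripheral subgroup must land on a unipotent subgroup of the lattice. The first case, that of two non-cocompact lattices in $\PSL(2,\Rb)$, is the Ehrenpreis conjecture for surfaces with cusps. To our knowledge it has remained open, and the purpose of this paper is to prove it.

All hyperbolic surfaces below are connected, oriented and complete, and all covers are unbranched.

\subsection{Nearly isometric covers}

\begin{theorem}[see Section~\ref{sec:proofs}]\label{thm:main}
Suppose that $X_1$ and $X_2$ are non-compact hyperbolic surfaces of finite area and $\epsilon>0$. Then there exist finite covers $X_1'\to X_1$ and $X_2'\to X_2$ and an orientation-preserving $(1+\epsilon)$-bilipschitz homeomorphism $X_1'\to X_2'$.
\end{theorem}

In particular, the covers can be chosen arbitrarily close in the Teichm\"uller metric. The closest earlier result is due to Kahn and Markovic~\cite{KM08}, who found covers which are close in the normalized Weil--Petersson metric. That controls the distortion on average, whereas Theorem~\ref{thm:main} controls it at every point.

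\subsection{Ideal triangulations}
We deduce Theorem~\ref{thm:main} from a statement about a single surface. Following Penner~\cite{Pen87}, a \emph{decoration} of a surface is a choice of a closed horocycle, not necessarily embedded, around each cusp. The \emph{lambda length} of a geodesic joining two cusps is $e^{\ell/2}$, where $\ell$ is the signed distance along the geodesic between the two horocycles.

\begin{theorem}[see Sections~\ref{sec:chains}--\ref{sec:closing}]\label{thm:pinched}
Suppose that $X$ is a non-compact hyperbolic surface of finite area and $\epsilon>0$. Then some finite cover of $X$ has a decoration and an ideal triangulation for which the lambda length of every edge lies in $(e^{-\epsilon},e^{\epsilon})$.
\end{theorem}

If all the lambda lengths equal one, then the surface covers the modular orbifold. So Theorem~\ref{thm:pinched} compares every cusped surface with $\PSL(2,\Zb)\backslash\Hb^2$. The relation between pinched lambda lengths and quasiconformal maps was studied by Penner and \v{S}ari\'c~\cite{PS08}.

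\subsection{Consequences for relatively Anosov representations}
A representation of a relatively hyperbolic group is \emph{relatively Anosov} if it has a continuous, equivariant, transverse and strongly dynamics-preserving map from the Bowditch boundary to a flag manifold, see~\cite[Sec.\ 1 and 13]{ZZ22a}. In $\PSL(2,\Rb)$ the images of such representations are the non-elementary finitely generated Fuchsian groups~\cite[Sec.\ 1]{ZZ22b}. For these groups the problem raised above now has a complete answer.

\begin{corollary}[see Section~\ref{sec:proofs}]\label{cor:fuchsian}
Suppose that $\Gamma\leq\PSL(2,\Rb)$ is a non-elementary finitely generated Fuchsian group and $\Delta\leq\PSL(2,\Rb)$ is a lattice. Then the following are equivalent:
\begin{enumerate}
\item For every $\epsilon>0$, an orientation-preserving $(1+\epsilon)$-bilipschitz homeomorphism of $\Hb^2$ conjugates a finite-index subgroup of $\Gamma$ into $\Delta$.
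\item Either $\Delta$ is cocompact and $\Gamma$ has no parabolic elements, or neither $\Delta$ nor $\Gamma$ is cocompact.
\end{enumerate}
\end{corollary}

The new case is the one where $\Delta$ is not cocompact. We also record two consequences in higher rank. Here $\ell(\gamma)$ is the translation length of $\gamma$ in $\Hb^2$, and for a matrix $g$ we write $\ell_k(g)$ for the logarithm of the ratio of its $k$-th and $(k+1)$-st largest eigenvalue moduli.

\begin{corollary}[see Section~\ref{sec:proofs}]\label{cor:higher}
Suppose that $\Gamma_1,\dots,\Gamma_n\leq \PSL(2,\Rb)$ are non-cocompact lattices and $\epsilon>0$. Then $\Gamma_1$ has a finite-index subgroup $\Gamma$ with the following properties.
\begin{enumerate}
\item For each $d\geq2$ there is a representation $\rho\colon\Gamma\to\SL(d,\Zb)$ which, for all $1\leq k<d$, is $\Psf_k$-Anosov relative to the cusp subgroups and satisfies
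$$
(1+\epsilon)^{-1}\ell(\gamma)\leq \ell_k(\rho(\gamma))\leq(1+\epsilon)\ell(\gamma)\quad\text{for all }\gamma\in\Gamma.
$$
\item There is a representation $(\rho_1,\dots,\rho_n)\colon\Gamma\to\Gamma_1\times\dots\times\Gamma_n$ which is relatively Anosov for the minimal parabolic subgroup of $\PSL(2,\Rb)^n$ and satisfies
$$
(1+\epsilon)^{-1}\ell(\gamma)\leq \ell(\rho_i(\gamma))\leq(1+\epsilon)\ell(\gamma)\quad\text{for all }\gamma\in\Gamma\text{ and all }i.
$$
Its image is Zariski-dense if no two of the $\Gamma_i$ are commensurable up to conjugacy in $\PGL(2,\Rb)$.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not show that a general higher-rank relatively Anosov representation, for instance a Zariski-dense cusped Hitchin representation, can be approximated in this way by integral ones. We also give no bound on the degrees of the covers.
\end{remark}

\subsection{Outline of the paper and proofs}

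\subsubsection{Reduction to linear equations}
Section~\ref{sec:prelims} contains background. In Section~\ref{sec:chains} we reduce Theorem~\ref{thm:pinched} to finding non-negative weights on finitely many decorated ideal triangles, so that every decorated edge receives the same weight from its two sides. The use of measures on ideal triangles and of the equidistribution of closed horocycles comes from~\cite{KM08}. The passage from weights to finite objects is standard, see for instance~\cite{Bow09,Cal09}.

\subsubsection{Solving the equations in the cusps}
Two families of horoballs are involved: the standard horoballs of $X$, and those of the decoration. Deep overlaps between the families can be counted from either side, and the two counts have to agree. This includes the very deepest overlaps, for which no equidistribution is available. In Section~\ref{sec:approx} we choose the sizes of the horoballs so that both counts begin with the same multiset, which consists of the products of a lambda length of $\PSL(2,\Zb)$ with a lambda length of $X$ (Lemma~\ref{lem:matching}). The result is a sequence of weights which solve the equations exactly outside a \emph{fixed} compact set, and approximately inside it.

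\subsubsection{Removing the error}
If the equations had no non-negative solution, there would be a cochain with positive coboundary on every triangle. In Section~\ref{sec:closing} we bound such a cochain in terms of its coboundary, and reach a contradiction by pairing it with the approximate solution. This step takes the place of the correction theory of~\cite{KM15}.

\subsubsection{The remaining proofs}
Section~\ref{sec:proofs} derives Theorem~\ref{thm:main} and the corollaries. Appendix~\ref{app} contains a homology computation used in Section~\ref{sec:closing}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Conventions}
\begin{itemize}
\item We write $\Gsf:=\PSL(2,\Rb)$. Until the end of Section~\ref{sec:closing} we fix $\epsilon\in(0,1/100)$ and a torsion-free non-cocompact lattice $\Gamma\leq\Gsf$, and put $X:=\Gamma\backslash\Hb^2$.
\item The notation $f\lesssim g$ means that $f\leq Cg$ for some constant $C$.
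\item Convergence of measures is tested on compactly supported continuous functions.
\item Euler's totient function is denoted by $\varphi$.
\end{itemize}

\subsection{Horocycles and frames}
Let $V:=(\Rb^2\smallsetminus\{0\})/\pm1$, with Lebesgue measure $du$. For $g\in\Gsf$, the vector $u=ge_1$ corresponds to the horocycle $g\{\operatorname{Im}z=1\}$, which is centered at $[u]\in\Rb\cup\{\infty\}$. The lambda length between two horocycles is
$$
\lambda(u,v):=\abs{\det(u,v)}.
$$
Put $y(u):=\lambda(e_1,u)$, and when $y(u)>0$ put $x(u):=[u]$. Then $u=\pm(xy,y)$, $du=y\,dx\,dy$, and
\begin{equation}\label{eq:lambda}
\lambda(u,v)=y(u)y(v)\abs{x(u)-x(v)}.
\end{equation}

We call elements of $\Gsf$ \emph{frames}, and identify $g$ with the pair $(u,\xi)=(ge_1,[ge_2])$. Such a frame is \emph{based at} $u$. The frames based at $u$ correspond to the points of the horocycle $u$. We fix a left-invariant Riemannian metric on $\Gsf$ for which this correspondence preserves arclength.

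Choose a sign for $u$. The vectors $v$ with $\lambda(u,v)=1$ are $v_\theta=v_0+\theta u$, where $\det(u,v_0)=1$ and $\theta\in\Rb$ is arclength along the horocycle. If $y(u)>0$, we choose the origin of $\theta$ so that
\begin{equation}\label{eq:vtheta}
y(v_\theta)=\abs{\theta}y(u)\quad\text{and}\quad x(v_\theta)=x(u)-\frac{1}{\theta\, y(u)^2}.
\end{equation}
We normalize Haar measure by $dg=du\,d\theta=dx\,dy\,dy'$, where $y'=\theta y$.

\subsection{Pinched triangles}
A \emph{triangle} is a triple $(u,v,w)\in V^3$ whose centers are distinct and in positive cyclic order. It is considered up to cyclic permutation unless we call it \emph{ordered}. Its \emph{corner} at $u$ is the arc of frames $(u,\xi)$ with $\xi$ between $[v]$ and $[w]$. This arc has length $\lambda(v,w)/(\lambda(u,v)\lambda(u,w))$.

A pair of vectors or a triangle is \emph{$a$-pinched} if all its lambda lengths lie in $(e^{-a},e^a)$. We say \emph{pinched} for $\epsilon$-pinched and \emph{tight} for $\epsilon/10$-pinched. A triangle is \emph{exact} if its lambda lengths equal one. The exact triangles at $u$ are the triples $(u,v_\theta,v_{\theta+1})$, so we may identify ordered exact triangles with frames.

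A triangle lies \emph{over} a set $K\subset\Gsf$ if $(u,[v])\in K$ for some two of its vertices $u,v$. The six frames which arise in this way from a pinched triangle are at uniformly bounded distance from each other.

\subsection{An invariant density}
Fix a smooth function $\kappa\geq0$ on $\Rb$ which is positive exactly on $(-\epsilon/4,\epsilon/4)$ and satisfies
\begin{equation}\label{eq:kappa}
\int\kappa(\eta)\,d\eta=\int e^{-2\eta}\kappa(\eta)\,d\eta=1.
\end{equation}
(Take a suitable convex combination of two probability densities, one concentrated near each end of the interval.) Rescaling the vertices of an ordered exact triangle by $e^{\eta_1},e^{\eta_2},e^{\eta_3}$ gives a diffeomorphism from $\Gsf\times\Rb^3$ onto the space of ordered triangles. Let $W$ be the Lebesgue density on $V^3$ of the image of $dg\otimes\kappa\otimes\kappa\otimes\kappa$.

\begin{lemma}\label{lem:W}\
\begin{enumerate}
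\item On triangles, $W$ is a smooth function of the lambda lengths and is invariant under cyclic permutations. It vanishes unless $\abs{\log\lambda}\leq\epsilon/2$ on all three sides, and it has a positive lower bound on tight triangles.
\item For $u\in V$ and Borel sets $B,B'\subset V$,
$$
\iint_{B\times B'}W(u,v,w)\,dv\,dw=\iint e^{-2\eta}\kappa(\eta)\,P_B(v_\theta)P_{B'}(v_{\theta+1})\,d\theta\,d\eta,
$$
where $v_\theta$ is associated to $e^{-\eta}u$ and $P_B(v):=\int\mathbf 1_B(e^{t}v)\kappa(t)\,dt$.
\item $\int W(u,v,w)\,dw=\int W(v,u,w)\,dw$ for all $u,v\in V$.
\item For every frame $(u,\xi)$, the integral of $W(u,v,w)\,dv\,dw$ over the triangles whose corner at $u$ contains $(u,\xi)$ equals $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The density is $\Gsf$-invariant, and equals $\kappa(\eta_1)\kappa(\eta_2)\kappa(\eta_3)$ times a positive smooth function of the $\eta_i$. Cyclic permutation of exact triangles is a right translation of $\Gsf$, so it preserves $dg$. The logarithms of the lambda lengths are the sums $\eta_i+\eta_j$, so a tight triangle has $\abs{\eta_i}\leq3\epsilon/20$. This proves (1).

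Part (2) follows from $dg=du\,d\theta$ and a change of variables. Part (3) holds because $\Gsf$ is transitive on ordered pairs with a given positive lambda length. For (4), the values of $\theta$ for which $\xi$ lies between $[v_\theta]$ and $[v_{\theta+1}]$ form an interval of length one. Now use (2) and Equation~\eqref{eq:kappa}.
\end{proof}

\subsection{Cusp vectors}
Let $\Lambda\subset V$ be the set of horocycles which project to primitive closed horocycles of length one in $X$. It has one $\Gamma$-orbit for each cusp. We use three classical facts.
\begin{itemize}
\item Distinct $c,c'\in\Lambda$ satisfy $\lambda(c,c')\geq1$ (Shimizu's lemma).
\item For $r>0$, the group $\Gamma$ acts cocompactly on
$$
K_r:=\{g\in\Gsf:\max(\lambda(c,ge_1),\lambda(c,ge_2))\geq r\text{ for all }c\in\Lambda\},
$$
and every $\Gamma$-cocompact set of frames lies in some $K_r$.
\item There is $b>0$ such that, for every bounded Jordan measurable set $\Omega\subset\Rb^2/\pm1$,
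\begin{equation}\label{eq:veech}
\lim_{R\to\infty}R^{-2}\,\#(\Lambda\cap R\Omega)=2b\operatorname{area}(\Omega).
\end{equation}
This is a form of the equidistribution of long closed horocycles, see~\cite{Vee98,BNRW20}. We need no error term.
\end{itemize}
From now on $r:=\epsilon/1000$ and $K:=K_r$.

\section{Chains of triangles}\label{sec:chains}

In this section we reduce Theorem~\ref{thm:pinched} to two propositions.

A \emph{vertex set} $\Vc$ is a disjoint union of finitely many orbits $t\,\Gamma c$ with $t>0$ and $c\in\Lambda$. Repetitions are allowed, and copies of the same vector count as different vertices. The \emph{edges} and \emph{triangles of $\Vc$} are the pinched pairs and pinched triangles with vertices in $\Vc$. The group $\Gamma$ acts freely on both. There are finitely many orbits, because $\Lambda\times\Lambda$ contains only finitely many orbits of distinct pairs with bounded lambda length.

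A \emph{chain} on $\Vc$ is a $\Gamma$-invariant function $Z\geq0$ on the triangles of $\Vc$, extended by zero to all other triples. Its \emph{boundary} is
$$
\partial Z(u,v):=\sum_wZ(u,v,w)-\sum_wZ(v,u,w),
$$
and $Z$ is a \emph{cycle} if $\partial Z=0$. If $u\in\Vc$ and $\xi$ is not a parabolic point of $\Gamma$, the \emph{flux} $\Fl_Z(u,\xi)$ is the total weight of the triangles with vertex $u$ whose corner contains $(u,\xi)$.

\begin{lemma}\label{lem:gluing}
If some vertex set carries a non-zero cycle, then the conclusion of Theorem~\ref{thm:pinched} holds for $X$ and $\epsilon$.
\end{lemma}

\begin{proof}
The condition $\partial Z=0$ is a finite homogeneous linear system with integer coefficients, so there is a non-zero cycle $Z$ with integer values. For each orbit of triangles $T$, take $Z(T)$ copies of the corresponding decorated ideal triangle. The sides in the orbit of an ordered edge $(u,v)$ are as numerous as those in the orbit of $(v,u)$. Pair them up, and glue each pair by the element of $\Gamma$ which matches them.

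The horocyclic arcs fit together into closed horocycles, so the resulting hyperbolic structure is complete. The gluing maps lie in $\Gamma$, so each component has a local isometry to $X$. By completeness and finiteness of area, this is a finite covering.
\end{proof}

\begin{definition}\label{defn:approx}
Suppose that $K'\subset\Gsf$ is $\Gamma$-cocompact. An \emph{approximate cycle over $K'$} is a sequence $(\Vc_j,m_j,Z_j)_{j\geq1}$ with the following properties. Each $\Vc_j$ is a vertex set whose orbits are colored white or black, $m_j\colon\Vc_j\to(0,\infty)$ is $\Gamma$-invariant, $Z_j$ is a chain on $\Vc_j$, and:
\begin{enumerate}
\item[(A1)] The white vertices lie in $(0,1]\cdot\Lambda$. The measure $\nu_j$ on $V$ which gives mass $m_j(u)$ to each white vertex $u$ converges to Lebesgue measure.
\item[(A2)] No frame in $K'$ is based at a black vertex, and no triangle of $\Vc_j$ over $K'$ has a black vertex. Uniformly on the triangles of $\Vc_j$ over $K'$,
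$$
\frac{Z_j(u,v,w)}{m_j(u)m_j(v)m_j(w)}-W(u,v,w)\to0.
$$
\item[(A3)] If $(u,[v])\notin K$, then $\partial Z_j(u,v)=0$. If $(u,\xi)\notin K$ and $\xi$ is not parabolic, then $\Fl_{Z_j}(u,\xi)=m_j(u)$.
\item[(A4)] For each $j$, the sum of $m_j$ over the orbits centered at a given cusp of $X$ does not depend on the cusp.
\end{enumerate}
\end{definition}

Note that (A3) involves the fixed set $K$, however large $K'$ is.

\begin{proposition}[see Section~\ref{sec:approx}]\label{prop:approx}
For every $\Gamma$-cocompact set $K'\subset\Gsf$ there is an approximate cycle over $K'$.
\end{proposition}

\begin{proposition}[see Section~\ref{sec:closing}]\label{prop:closing}
There is a $\Gamma$-cocompact set $K'\subset\Gsf$ such that: if $(\Vc_j,m_j,Z_j)_{j\geq1}$ is an approximate cycle over $K'$, then $\Vc_j$ carries a non-zero cycle for all large $j$.
\end{proposition}

Theorem~\ref{thm:pinched} follows from these propositions and Lemma~\ref{lem:gluing}.

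\section{Building approximate cycles}\label{sec:approx}

In this section we prove Proposition~\ref{prop:approx}. The construction depends on a small number $\delta$ with $1/\delta\in\Zb$ and on a large integer $M$. Put
$$
y_1:=\delta^5,\qquad s:=M^{-2},\qquad m_0:=\frac{\pi^2s^2}{12\,b\log M}.
$$
Limits and $o(1)$ terms refer to $M\to\infty$ with $\delta$ fixed. We always assume that $M$ is large in terms of $\delta$.

\subsection{The vertices}
The white vertices consist of $\varphi(n)$ copies of $sn\Lambda$ for each $1\leq n\leq M$. Each has weight $m_0$. Since $sn\leq1/M$ and
\begin{equation}\label{eq:totient}
\sum_{n\leq M}\frac{\varphi(n)}{n^2}\sim\frac{6}{\pi^2}\log M,
\end{equation}
Equation~\eqref{eq:veech} shows that the associated measure $\nu$ converges to Lebesgue measure. This is (A1).

The rest of the construction is made for one vector $c$ in each orbit of $\Lambda$, and is then transported by $\Gamma$. While working with $c$ we conjugate $\Gamma$ so that $c=e_1$. Then the stabilizer $\Gamma_c$ acts by $(x,y)\mapsto(x+n,y)$, $n\in\Zb$.

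Let $1\leq q_1\leq q_2\leq\cdots$ be the values of $y$ on $\Gamma_c\backslash(\Lambda\smallsetminus\{c\})$, listed with multiplicity. Applying Equation~\eqref{eq:veech} to the region $\{0\leq x<1,\ 0<y\leq1\}$ and then summing by parts gives
\begin{equation}\label{eq:Q}
Q(t):=\#\{k:q_k\leq t\}\sim bt^2\quad\text{and}\quad\sum_{q_k\leq M}q_k^{-2}\sim2b\log M.
\end{equation}
For each $k$ with $q_k\leq M$ put $\tau_k:=\beta sq_k$, where $\beta=\beta(c,M)>0$ is defined by
\begin{equation}\label{eq:normalization}
\frac{6}{\pi^2}\,m_0\sum_{q_k\leq M}\tau_k^{-2}=1.
\end{equation}
By Equation~\eqref{eq:Q} we have $\beta\to1$, and in particular $\tau_k\leq2/M$.

The black vertices centered at this cusp form the orbits of the vectors $c_k:=\tau_k^{-1}c$, and we give $c_k$ the weight $m_0\tau_k^{-2}$. The total white weight is the same at every cusp, and by Equation~\eqref{eq:normalization} so is the total black weight. This is (A4).

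\subsection{Rows and slots}
A \emph{row} is a $\Gamma_c$-orbit of white vertices with $y>0$. Its \emph{level} is the common value of $y$. A \emph{slot} is a triple $(k,n,a)$ where $q_k\leq M$, $n\geq1$ and $a\in(\Zb/n\Zb)^\times$. Its \emph{level} is $n\tau_k$. The vertices were chosen so that the following holds.

\begin{lemma}\label{lem:matching}
List the rows and the slots in order of increasing level. Then the ratio of the level of the $i$-th row to the level of the $i$-th slot converges to $1$, uniformly in $i\geq1$.
\end{lemma}

\begin{proof}
Let $\Phi(t):=\sum_{n\leq t}\varphi(n)$, so that $\Phi(t)\sim3t^2/\pi^2$. The number of rows of level at most $st$ and the number of slots of level at most $\beta st$ are respectively
$$
N_1(t)=\sum_{n\leq M}\varphi(n)\,Q(t/n)\quad\text{and}\quad N_2(t)=\sum_{q_k\leq M}\Phi(t/q_k).
$$
If $nq_k\leq M$, then both $n$ and $q_k$ are at most $M$. So for $t\leq M$,
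$$
N_1(t)=\sum_{nq_k\leq t}\varphi(n)=N_2(t).
$$

Now let $t\geq M$, and fix a large $R$. The terms of $N_1(t)$ with $n>M/R$ contribute $O(t^2\log R)$. In the remaining terms $t/n\geq R$, so $Q(t/n)$ is close in ratio to $bt^2/n^2$. The sum $N_2(t)$ splits in the same way according to whether $q_k>M/R$. Let $M\to\infty$ and then $R\to\infty$. Equations~\eqref{eq:totient} and~\eqref{eq:Q} show that $N_1(t)$ and $N_2(t)$ are both
$$
(1+o(1))\frac{6b}{\pi^2}\,t^2\log M,
$$
uniformly for $t\geq M$. The lemma follows by inverting the two counting functions, since $\beta\to1$.
\end{proof}

Call a slot \emph{deep} if its level is less than $y_1$. The $i$-th row is \emph{matched} with the $i$-th slot, and is \emph{deep} if that slot is deep. The other rows and slots are \emph{shallow}. By Lemma~\ref{lem:matching}, the restriction of $\nu$ to the shallow rows converges to Lebesgue measure on $\{y\geq y_1\}$.

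\subsection{Random Farey tessellations}
Given $k$ with $q_k\leq M$ and $\abs{\eta}<\epsilon/4$, put $\tau:=e^{-\eta}\tau_k$. For $t\in[0,\tau^{-2})$ consider the tessellation of $\Hb^2$ by exact triangles whose vertices are
$$
\pm\left(a\tau^{-1}+tn\tau,\ n\tau\right),\qquad\gcd(a,n)=1.
$$
It is the image of the decorated Farey tessellation under an element of $\Gsf$. One vertex is $e^\eta c_k$. The others have $n\geq1$ and coordinates
$$
x=t+\frac{a}{n\tau^2},\qquad y=n\tau,
$$
and we assign such a vertex to the slot $(k,n,a\bmod n)$.

Weight these tessellations by $m_0e^{-2\eta}\kappa(\eta)\,d\eta\,dt$, and sum over $k$. This measure is invariant under all translations in $x$. By the \emph{intensity} of a set of vertices, edges or triangles we mean the integral of their expected number. By Equation~\eqref{eq:kappa}:
\begin{itemize}
\item the vertices of any one slot have intensity $m_0\,dx$ in the coordinate $x$, and
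\item the tessellations with a given $k$ have total weight $m_0\tau_k^{-2}$.
\end{itemize}

We next rescale each vertex $p$ with $y(p)>0$ to a vector $\hat p:=e^{\eta_p}p$. If the slot of $p$ is deep, which means that $e^\eta y(p)<y_1$, we take $\eta_p:=\eta$. Otherwise we draw $\eta_p$ from $\kappa$ conditioned on $e^{\eta_p}y(p)\geq y_1$. These draws are independent for different vertices.

\begin{lemma}\label{lem:limits}\
\begin{enumerate}
\item The intensity $\sigma$ of the vectors $\hat p$, for $p$ in the shallow slots, is the product of $dx$ with an atomless measure in $y$. It converges to Lebesgue measure on $\{y\geq y_1\}$.
\item The intensity of the rescaled ordered triangles $(\hat p_1,\hat p_2,\hat p_3)$ converges to $W\,du\,dv\,dw$ on the region where $y(u)>0$ and $y(v),y(w)>2y_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (1) follows from translation invariance and the definition of $\eta_p$.

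Fix $k$ and $\eta$. In the coordinates $(x,y,y')$ on $\Gsf$, the ordered triangles are uniformly distributed in $x$, and $(y,y')$ runs over $\tau(n,n')$ with $n\geq1$ and $\gcd(n,n')=1$. Coprime pairs have density $6/\pi^2$, and $\tau\to0$ uniformly. Since $\tau^{-2}e^{-2\eta}=\tau_k^{-2}$, Equation~\eqref{eq:normalization} shows that the joint intensity of an ordered triangle and the parameter $\eta$ converges to $dg\otimes\kappa$ on $\{y>0\}$. In the same way, the joint intensity of a vertex and $\eta$ converges to $du\otimes\kappa$.

If $p$ is fixed and $\eta$ has law $\kappa$, then $\eta_p$ also has law $\kappa$. If moreover $y(p)>e^{\epsilon/4}y_1$, then $\eta_p$ is independent of $\eta$ and of the other draws. The rule defining $\eta_p$ is continuous outside a null set, so we may pass to the limit. Part (2) now follows from the definition of $W$, and part (1) from Equation~\eqref{eq:kappa}.
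\end{proof}

\subsection{Moving the vertices}
Divide the vertices in the shallow rows into \emph{slabs} by cutting at the levels $y_1e^{i\delta}$, $i\geq1$, and stop at the first such level above $20r$. Divide each slab into \emph{cells} by cutting at the values $x\in\delta\Zb$. Modulo $\Gamma_c$, the number of cells does not depend on $M$.

Starting at $y=y_1$, cut off consecutive horizontal strips so that the $\sigma$-mass of the $i$-th strip modulo $\Gamma_c$ equals the $\nu$-mass of the $i$-th slab modulo $\Gamma_c$. Cut each strip at the integer values of $x$. Then cut each piece into $1/\delta$ consecutive \emph{rectangles}, whose $\sigma$-masses equal the $\nu$-masses of the corresponding cells. By Lemma~\ref{lem:limits}(1) this is possible, and each rectangle converges to the region $\{l\delta\leq x<(l+1)\delta,\ y_1e^{i\delta}\leq y<y_1e^{(i+1)\delta}\}$ associated to its cell.

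We now move each vertex $p$ of a tessellation with $y(p)\leq10r$ to a point of the vertex set.
\begin{itemize}
\item The vertex $e^\eta c_k$ moves to the black vertex $c_k$.
\item A vertex in a deep slot moves to the vertex of the matched row whose $x$-coordinate has the same integer part.
\item A vertex $p$ in a shallow slot moves to a uniformly random vertex of the cell whose rectangle contains $\hat p$. These choices are independent.
\end{itemize}
A move changes $x$ by at most $1$ and $\log y$ by at most $\epsilon/3$. By Equation~\eqref{eq:lambda}, adjacent vertices with $0<y\leq10r$ have $x$-coordinates at least $(10r)^{-2}$ apart. So each triangle whose vertices have $y\leq 10r$ moves to a pinched triangle with the same orientation. The same holds for the triangles at $e^\eta c_k$, since that vertex is only rescaled by $e^{-\eta}$. Let $Z_c(u,v,w)$ be the intensity of the triangles which move to $(u,v,w)$. This function is $\Gamma_c$-invariant.

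The construction was designed to have the following property.
\begin{enumerate}
\item[($*$)] If $u$ is a black vertex $c_k$ or a white vertex with $0<y(u)\leq3r$, then the intensity of the vertices which move to $u$ is exactly the weight of $u$.
\end{enumerate}

\subsection{The chain}
Call a pinched triangle \emph{high at $c\in\Lambda$} if all its vertices $u$ satisfy $\lambda(c,u)\leq3r$. A triangle is high at no more than one $c$. Indeed, otherwise the Pl\"ucker relation would give $\lambda(c,c')\lambda(u,v)\leq18r^2$ for some $c\neq c'$, contrary to Shimizu's lemma. A pinched triangle with vertex $c_k$ is high at $c$, because $\tau_k\to0$. Define a chain by
$$
Z(u,v,w):=\begin{cases}Z_c(u,v,w)&\text{if $(u,v,w)$ is high at $c$,}\\ m_0^3\,W(u,v,w)&\text{if $(u,v,w)$ is not high.}\end{cases}
$$

\begin{lemma}
The chain $Z$ satisfies (A3).
\end{lemma}

\begin{proof}
Suppose that $g=(u,\xi)\notin K$ and $u$ is a vertex. We may assume that $y(ge_1)<r$ and $y(ge_2)<r$ in the coordinates of $c=e_1$. Then $u$ is either a black vertex $c_k$ or a white vertex with $y(u)>0$. Indeed, a white vertex centered at $[c]$ would give $y(ge_2)\geq1$, and a black vertex centered elsewhere has $y(u)\geq1$.

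Consider a pinched triangle whose closed corner at $u$ contains $g$. Its other vertices have the form $\lambda(ge_2+\theta ge_1)$ with $\lambda\leq e^\epsilon$ and $\abs\theta\leq e^{3\epsilon}$. So it is high at $c$, and we may compute with $Z_c$.

Suppose that $\xi=[v]$. An edge of a tessellation which moves to $(u,v)$ has $y\leq4r$ at both ends. So both adjacent triangles are moved, and they land on opposite sides of $(u,v)$. Hence $\partial Z(u,v)=0$.

Suppose that $\xi$ is not parabolic, and let $p$ be a vertex which moves to $u$. The triangles at $p$ whose vertices have $y\leq10r$ move to triangles with consecutive corners at $u$. If $u$ is black, these corners fill the horocycle. If $u$ is white, then Equation~\eqref{eq:vtheta} shows that the two extreme neighbors lie on opposite sides of $u$ and have $y\geq 7r$. In both cases exactly one of the corners contains $g$. So ($*$) shows that $\Fl_Z(u,\xi)$ is the weight of $u$.
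\end{proof}

It remains to verify (A2). Fix $K'$. There is $y_*>0$, depending only on $K'$, such that every pinched triangle over $K'$ has at least two vertices with $y\geq y_*$, in the coordinates of any $c\in\Lambda$. Since $\tau_k\to0$, the assertions in (A2) about black vertices hold. We assume from now on that $y_1<y_*/100$.

\begin{lemma}\label{lem:density}
There is a constant $C$, independent of $\delta$ and $M$, such that every triangle of the vertex set over $K'$ satisfies
$$
\abs{m_0^{-3}Z(u,v,w)-W(u,v,w)}\leq C\delta+o(1),
$$
uniformly in the triangle.
\end{lemma}

\begin{proof}
We may assume that the triangle is high at $c=e_1$ and that $y(v),y(w)\geq y_*$. Let $B$ and $B'$ be the rectangles associated to the cells of $v$ and $w$. Then $\sigma(B)$ and $\sigma(B')$ are bounded below by a constant times $\delta^2$.

\medskip
\noindent\textbf{Case 1:} Assume the row of $u$ is shallow. Let $B''$ be the rectangle of its cell. Then $m_0^{-3}Z(u,v,w)$ is the intensity of rescaled triangles in $B''\times B\times B'$, divided by $\sigma(B'')\sigma(B)\sigma(B')$. Only finitely many triples of cells occur modulo $\Gamma_c$. So by Lemma~\ref{lem:limits}, this quotient is within $o(1)$ of the average of $W$ over the product of the limiting rectangles. On that product the logarithms of the lambda lengths are within $O(\delta)+o(1)$ of those of $(u,v,w)$, by Equation~\eqref{eq:lambda}. The estimate follows from Lemma~\ref{lem:W}(1).

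\medskip
\noindent\textbf{Case 2:} Assume the row of $u$ is deep. Let $d<y_1$ be the level of the matched slot, and let $J$ be the interval between consecutive integers which contains $x(u)$. For $x\in J$, let $u_x$ be the vector with coordinates $(x,d)$.

The vertices which move to $u$ have the form $e^{-\eta}u_x$ with $x\in J$. Their neighbors in the tessellation are the associated vectors $v_\theta$ with $\theta\in\theta_0+\Zb$, where $\theta_0$ depends only on the slot. Hence
\begin{equation}\label{eq:deep}
\frac{Z(u,v,w)}{m_0^3}=\frac{1}{\sigma(B)\sigma(B')}\int_J\ \sum_{\theta\in\theta_0+\Zb}\int e^{-2\eta}\kappa(\eta)P_B(v_\theta)P_{B'}(v_{\theta+1})\,d\eta\,dx.
\end{equation}

We claim that replacing the sum by an integral over $\theta\in\Rb$ changes the integral over $J$ by $O(y_1)$. Fix $x$. For each $\theta$, replace the variable $\eta$ by
$$
z:=x(v_\theta)=x-\frac{e^{2\eta}}{\theta d^2},\qquad\text{so that}\qquad\abs{d\eta}=\frac{\abs{dz}}{2\abs{x-z}}.
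$$
Only values of $z$ in the base of the rectangle $B$ contribute. They form an interval of length at most $1$. On it $\abs{x-z}\geq1/y_1$, by Equation~\eqref{eq:lambda} applied to $(u,v)$.

Now fix $z$ as well. On the support of the integrand, $\theta$ has constant sign and $\abs\theta\geq2$. In this range each of
\begin{gather*}
\eta=\tfrac12\log\big(\theta d^2(x-z)\big),\qquad x(v_{\theta+1})=x-(x-z)\frac{\theta}{\theta+1},\\
y(v_\theta)=\frac{\abs\theta}{\sqrt{\theta(x-z)}},\qquad y(v_{\theta+1})=\frac{\abs{\theta+1}}{\sqrt{\theta(x-z)}}
\end{gather*}
is a monotone function of $\theta$. Each of $P_B$ and $P_{B'}$ is the indicator of an interval in the $x$-coordinate, multiplied by a difference of two monotone $[0,1]$-valued functions of the $y$-coordinate. So the total variation of the integrand in $\theta$ is bounded in terms of $\kappa$. The sum of a function over $\theta_0+\Zb$ differs from its integral by at most its total variation. Integrating this bound against $dz/(2\abs{x-z})$ proves the claim.

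By the claim and Lemma~\ref{lem:W}(2), Equation~\eqref{eq:deep} becomes
$$
\frac{Z(u,v,w)}{m_0^3}=\frac{1}{\sigma(B)\sigma(B')}\int_J\iint_{B\times B'}W(u_x,v',w')\,dv'\,dw'\,dx+O(y_1\delta^{-4}).
$$
The last term is $O(\delta)$. The $\sigma$-masses of $B$ and $B'$ are $1+o(1)$ times their areas. By Lemma~\ref{lem:matching} we have $d/y(u)=1+o(1)$, uniformly in $u$. So Equation~\eqref{eq:lambda} shows that the lambda lengths of $(u_x,v',w')$ are within $O(\delta)+o(1)$ of those of $(u,v,w)$. Lemma~\ref{lem:W}(1) completes the proof.
\end{proof}

Finally, take $\delta_j\to0$ and let $M_j\to\infty$ sufficiently fast. The resulting sequence satisfies (A1)--(A4), which proves Proposition~\ref{prop:approx}.

\section{From approximate cycles to cycles}\label{sec:closing}

In this section we prove Proposition~\ref{prop:closing}. We first make some choices which determine $K'$ and do not depend on the approximate cycle.

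\subsection*{Step 1: A reference complex}
Let $\Kc$ be the $2$-dimensional simplicial complex with vertex set $\Gsf$, in which two or three frames span a simplex when the vectors at which they are based are pairwise tight.

\begin{lemma}\label{lem:H1}
The complex $\Kc$ is connected and $H_1(\Kc;\Rb)=0$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app}.
\end{proof}

Given a pinched pair $(u,v)$, there is one vector $w$ on each side of it with $\lambda(u,w)=\lambda(v,w)=1$. Fix $R$ such that some frame based at $w$ always lies within distance $R-1$ of both $(u,[v])$ and $(v,[u])$. Call $A\in\Gsf$ a \emph{neighbor} of a frame $g=(u,\xi)$ if $\dist(A,g)\leq R+2$ and $(u,Ae_1)$ is $\epsilon/30$-pinched.

There are constants $k_0,R'$ and a union $\Ac\subset\Gsf$ of finitely many $\Gamma$-orbits with the following properties.
\begin{enumerate}
\item[(a)] Suppose that $(u,v)$ is pinched and $(u,[v])\in K$. Then on each side of $(u,v)$ there is a vector $Ae_1$, with $A\in\Ac$ within distance $R$ of $(u,[v])$ and $(v,[u])$, such that $(u,Ae_1)$ and $(v,Ae_1)$ are $\epsilon/30$-pinched.
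\item[(b)] Suppose that $A,A'\in\Ac$ are neighbors of $g=(u,\xi)\in K$. Then there is a sequence $A=A_0,\dots,A_k=A'$ in $\Ac$, with $k\leq k_0$ and $\dist(A_i,g)\leq R'$, such that $u,A_ie_1,A_{i+1}e_1$ are pairwise $\epsilon/20$-pinched for each $i$.
\end{enumerate}
To see this, note that the corner of an $\epsilon/30$-pinched triangle can have any length close to $1$. Taking such steps forwards and backwards along the horocycle $u$, we can cover any bounded displacement in a bounded number of steps. So (b) holds with room to spare if the intermediate frames may be arbitrary. It then suffices to take $\Ac$ sufficiently dense in a large bounded neighborhood of $K$.

Join $A,B\in\Ac$ by an edge if $\dist(A,B)\leq2R'$ and $(Ae_1,Be_1)$ is $\epsilon/20$-pinched. Since $\Kc$ is connected and $\Gamma$ is finitely generated, this graph lies in a connected $\Gamma$-invariant subgraph $\Gc\subset\Kc$ with finite quotient.

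The real $1$-cycles of $\Gc$ project onto a subspace $H$ of the finite-dimensional space of $1$-chains of $\Gamma\backslash\Gc$. Choose finitely many $1$-cycles of $\Gc$ whose projections span $H$. By Lemma~\ref{lem:H1}, each bounds a finite real $2$-chain in $\Kc$. Let $\Kc_0$ be the union of $\Gc$ with the orbits of the supports of these $2$-chains.

Choose a disc $U\subset V$ centered at $e_1$, and call $AU$ the \emph{box} of a vertex $A$ of $\Kc_0$. If $U$ is small, then replacing each $Ae_1$ by any point of its box leaves the simplices of $\Kc_0$ tight. It also leaves the pairs involving $\Ac$ in (a) and (b) tight, and does not change sides in (a). Fix $R''$ so that, after such replacements, all six frames of each triangle in (b) lie within distance $R''$ of $g$.

Finally, choose a $\Gamma$-cocompact set $K'$ which contains the $R''$-neighborhood of $K$. We take it so large that the following triangles lie over $K'$: those spanned by the boxes of a $2$-simplex of $\Kc_0$, and all pinched triangles with a closed corner meeting $K$.

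\subsection*{Step 2: The dual cochain}
Let $(\Vc_j,m_j,Z_j)_{j\geq1}$ be an approximate cycle over $K'$. We drop the index $j$. Implicit constants do not depend on $j$, and $o(1)$ refers to $j\to\infty$.

By (A1), (A2) and parts (3) and (4) of Lemma~\ref{lem:W},
\begin{equation}\label{eq:errors}
\partial Z(u,v)=o(1)\,m(u)m(v)\quad\text{and}\quad\Fl_Z(u,\xi)-m(u)=o(1)\,m(u)
\end{equation}
for frames $(u,[v])$ and $(u,\xi)$ in $K$. These estimates are uniform. Indeed, modulo $\Gamma$ the integrands form a compact family of continuous functions, restricted in the second case to regions bounded by lines through the origin.

Suppose for a contradiction that $j$ is large and $\Vc$ carries no non-zero cycle. Gordan's theorem of the alternative says that a real matrix either has a non-zero non-negative vector in its kernel, or has a strictly positive vector in its row space. So there is a $\Gamma$-invariant antisymmetric function $\alpha$ on the edges of $\Vc$ with
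$$
d\alpha(u,v,w):=\alpha(u,v)+\alpha(v,w)+\alpha(w,u)>0
$$
for every triangle of $\Vc$. For any invariant antisymmetric function $\omega$ on edges, we have
\begin{equation}\label{eq:stokes}
\ip{d\omega,Z}:=\sum_{T}Z(T)\,d\omega(T)=\sum_{\{u,v\}}\omega(u,v)\,\partial Z(u,v),
\end{equation}
where the sums run over $\Gamma$-orbits of triangles and of edges. Let
$$
E:=\sum m(u)m(v)m(w)\,d\alpha(u,v,w),
$$
summed over the orbits of tight triangles of $\Vc$ over $K'$. By (A1), (A2) and Lemma~\ref{lem:W}(1),
\begin{equation}\label{eq:lower}
0<E\lesssim\ip{d\alpha,Z}.
\end{equation}
We will show that $\ip{d\alpha,Z}=o(1)E$.

\subsection*{Step 3: Potentials along horocycles}
When a vertex $A$ of $\Kc_0$ appears as an argument of $\alpha$ or $d\alpha$, we average that argument over the white vertices in $AU$, using the weights $m$. By (A1) the total weight of a box is bounded below. So $\abs{d\alpha(A,B,C)}\lesssim E$ for each $2$-simplex of $\Kc_0$.

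\begin{lemma}\label{lem:F}
There are a homomorphism $\chi\colon\Gamma\to\Rb$ and a function $F$ on the vertices of $\Gc$ such that $F(\gamma A)=F(A)+\chi(\gamma)$ and
$$
\abs{\alpha(A,B)-F(B)+F(A)}\lesssim E
$$
for every edge $(A,B)$ of $\Gc$.
\end{lemma}

\begin{proof}
The averaged function $\alpha$ is a linear functional on the $1$-chains of $\Gamma\backslash\Gc$. By the choice of $\Kc_0$, its restriction to $H$ has norm $\lesssim E$. Extend this restriction to a functional $\alpha_0$ of norm $\lesssim E$. Then $\alpha-\alpha_0$ vanishes on every $1$-cycle of $\Gc$, so it is the coboundary of a function $F$. Since $\alpha-\alpha_0$ is $\Gamma$-invariant and $\Gc$ is connected, $F\circ\gamma-F$ is a constant $\chi(\gamma)$.
\end{proof}

Cut the horocycle of each vertex of $\Vc$ into closed \emph{arcs}, in a $\Gamma$-invariant way. We cut only at frames $(u,\xi)$ with $\xi$ not parabolic. By (A1) we can arrange that the arcs of white vertices have length in $[1/2,1]$. For an edge $(u,v)$, let $I(u,v)$ be the arc of $u$ which contains $(u,[v])$.

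Call an arc \emph{low} if it meets $K$. Its vertex is then white. For each low arc $I$ of a vertex $u$, choose equivariantly a frame $g_I\in I\cap K$ and, using (a), a neighbor $A_I\in\Ac$ of $g_I$ with $\dist(A_I,g_I)\leq R$. Define
$$
\psi(I):=\alpha(u,A_I)-F(A_I).
$$
Then $\psi(\gamma I)=\psi(I)-\chi(\gamma)$. Since $\Gamma$ acts freely on arcs, we can extend $\psi$ to all arcs so that this identity still holds.

For a low arc $I$ of $u$, also put $m(I):=m(u)$ and
$$
D(I):=E+\sum m(v)m(w)\,d\alpha(u,v,w),
$$
where the sum is over the tight triangles $(u,v,w)$ of $\Vc$ with $\dist((u,[v]),g_I)\leq R''$. By (A1), the sum of $m(I)$ over the orbits of low arcs is bounded. Also, each triangle occurs in $D(I)$ for a bounded number of arcs $I$. Hence
\begin{equation}\label{eq:D}
\sum_{I\text{ low, mod }\Gamma}m(I)D(I)\lesssim E.
\end{equation}

\begin{lemma}\label{lem:potential}\
\begin{enumerate}
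\item If $I$ and $I'$ are adjacent low arcs of a vertex, then $\abs{\psi(I)-\psi(I')}\lesssim D(I)$.
\item If $\partial Z(u,v)\neq0$, then $I:=I(u,v)$ and $I':=I(v,u)$ are low, and
$$
\abs{\alpha(u,v)-\psi(I)+\psi(I')}\lesssim D(I)+D(I').
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be a low arc of $u$, and write $a(u,A):=\alpha(u,A)-F(A)$. For consecutive terms $A,B$ of a sequence as in (b) at $g_I$,
$$
a(u,A)-a(u,B)=d\alpha(u,A,B)-\big(\alpha(A,B)-F(B)+F(A)\big).
$$
By Lemma~\ref{lem:F} and the choice of $R''$, the right side is $O(D(I))$. So (b) gives
\begin{equation}\label{eq:neighbor}
\abs{a(u,A)-\psi(I)}\lesssim D(I)\quad\text{for every neighbor $A\in\Ac$ of $g_I$.}
\end{equation}
In (1) we have $\dist(g_I,g_{I'})\leq2$, so $A_{I'}$ is a neighbor of $g_I$. This proves (1).

In (2), the frames $(u,[v])$ and $(v,[u])$ lie in $K$ by (A3), so both arcs are low. Let $A,A'\in\Ac$ be given by (a), one on each side of $(u,v)$. Label them so that $(u,v,w)$ is a triangle for $w\in AU$ and $(v,u,w')$ is a triangle for $w'\in A'U$. Averaging the inequality $d\alpha>0$ over these two families gives
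$$
a(u,A)-a(v,A)\leq\alpha(u,v)\leq a(u,A')-a(v,A').
$$
Both $A$ and $A'$ are neighbors of $g_I$ and of $g_{I'}$. So Equation~\eqref{eq:neighbor} proves (2).
\end{proof}

\subsection*{Step 4: The contradiction}
Define an invariant antisymmetric function on the edges of $\Vc$ by
$$
\alpha'(u,v):=\psi(I(u,v))-\psi(I(v,u)).
$$
For a low arc $I$ of $u$, the total weight of the white vertices $v$ with $I(u,v)=I$ is bounded, by (A1). So Lemma~\ref{lem:potential}(2) and Equations~\eqref{eq:errors}, \eqref{eq:stokes} and~\eqref{eq:D} give
\begin{equation}\label{eq:first}
\abs{\ip{d(\alpha-\alpha'),Z}}\leq o(1)\sum_{I\text{ low, mod }\Gamma}m(I)D(I)=o(1)E.
\end{equation}

It remains to estimate $\ip{d\alpha',Z}$. Orient each horocycle so that $\xi$ moves in the positive direction. For a cut point $p$, let $u_p$ be its vertex. Put $\Delta\psi(p):=\psi(I^-)-\psi(I^+)$, where $I^-$ and $I^+$ are the arcs just before and just after $p$.

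The corner at $u$ contributes $\psi(I(u,v))-\psi(I(u,w))$ to $d\alpha'(u,v,w)$. This is the sum of $\Delta\psi(p)$ over the cut points in that corner. Therefore
$$
\ip{d\alpha',Z}=\sum_{p\bmod\Gamma}\Fl_Z(p)\,\Delta\psi(p).
$$
The sum of $\Delta\psi(p)$ over one period of the horocycle $u$ is $\chi(\gamma_u)$, where $\gamma_u$ is the positive generator of the stabilizer of $u$. The positive peripheral classes, one for each cusp, add up to zero in $H_1(X;\Rb)$. So (A4) implies that
$$
\sum_{p\bmod\Gamma}m(u_p)\,\Delta\psi(p)=\sum_{u\bmod\Gamma}m(u)\chi(\gamma_u)=0.
$$
Subtracting, we obtain
$$
\ip{d\alpha',Z}=\sum_{p\bmod\Gamma}\big(\Fl_Z(p)-m(u_p)\big)\Delta\psi(p).
$$
By (A3), only cut points in $K$ contribute, and both arcs at such a point are low. So Lemma~\ref{lem:potential}(1) and Equations~\eqref{eq:errors} and~\eqref{eq:D} give $\ip{d\alpha',Z}=o(1)E$.

Together with Equation~\eqref{eq:first}, this shows that $\ip{d\alpha,Z}=o(1)E$. For large $j$ this contradicts Equation~\eqref{eq:lower}. This proves Proposition~\ref{prop:closing}, and hence Theorem~\ref{thm:pinched}.

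\section{Proofs of Theorem~\ref{thm:main} and its corollaries}\label{sec:proofs}

We first convert Theorem~\ref{thm:pinched} into a statement about groups.

\begin{proposition}\label{prop:modular}
Suppose that $\Gamma\leq\Gsf$ is a non-cocompact lattice and $L>1$. Then an orientation-preserving $L$-bilipschitz homeomorphism of $\Hb^2$ conjugates a torsion-free finite-index subgroup of $\Gamma$ onto a finite-index subgroup of $\PSL(2,\Zb)$.
\end{proposition}

\begin{proof}
We may assume that $\Gamma$ is torsion-free. Let $X'$ be a cover of $\Gamma\backslash\Hb^2$ given by Theorem~\ref{thm:pinched}, with $\epsilon$ small. Let $Y$ be the decorated surface obtained by gluing exact triangles in the same pattern. The two exact triangles on a pair $(u,v)$ have third vertices $u\pm v$. So $Y$ develops onto the decorated Farey tessellation, and its holonomy group has finite index in $\PSL(2,\Zb)$.

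We define a map $X'\to Y$ on each ideal triangle separately. In the upper half-plane, normalize a vertex so that its horocycle is $\{\operatorname{Im}z=1\}$ and the adjacent sides are $\operatorname{Re}z=0$ and $\operatorname{Re}z=h$. Then $e^{-3\epsilon}<h<e^{3\epsilon}$ in $X'$, and $h=1$ in $Y$. On the part of the triangle where $\operatorname{Im}z\geq2$, use the map which divides $\operatorname{Re}z$ by $h$ and preserves $\operatorname{Im}z$. It is $e^{3\epsilon}$-bilipschitz, and is isometric on the two sides.

Removing these three parts leaves a compact right-angled hexagon with geodesic and horocyclic sides. It depends smoothly on the three lambda lengths. So for small $\epsilon$ it has an $L$-bilipschitz map onto the hexagon of an exact triangle, with constant speed on each side.

On an edge of the triangulation, the resulting map depends only on the decoration. So the maps on the triangles fit together into an $L$-bilipschitz homeomorphism $X'\to Y$. Its lift to $\Hb^2$ is the required map.
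\end{proof}

Now let $\Gamma_1,\dots,\Gamma_n$ be non-cocompact lattices and $\epsilon>0$. Apply Proposition~\ref{prop:modular} to each of them with $L=\sqrt{1+\epsilon}$, and intersect the resulting subgroups of $\PSL(2,\Zb)$. This gives a torsion-free finite-index subgroup $\Gamma_0\leq\PSL(2,\Zb)$ and $L$-bilipschitz maps $f_i$ such that
$$
\Gamma_i':=f_i^{-1}\Gamma_0f_i
$$
is a finite-index subgroup of $\Gamma_i$ for each $i$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $X_i=\Gamma_i\backslash\Hb^2$ and put $X_i':=\Gamma_i'\backslash\Hb^2$. Then $f_2^{-1}\circ f_1$ descends to a $(1+\epsilon)$-bilipschitz homeomorphism $X_1'\to X_2'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fuchsian}]
(1) $\implies$ (2): A bilipschitz conjugacy preserves parabolic elements, and a cocompact lattice has none. A non-cocompact lattice is virtually free, so it contains no closed surface group.

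(2) $\implies$ (1): We may assume that $\Gamma$ and $\Delta$ are torsion-free. Along each boundary geodesic of the convex core of $\Gamma\backslash\Hb^2$, attach a hyperbolic surface with one geodesic boundary component of the same length. Use a one-holed torus if $\Delta$ is cocompact, and a disc with two cusps otherwise. This embeds $\Gamma$ in a lattice $\Gamma^+$ which, by (2), is cocompact exactly when $\Delta$ is. It suffices to prove (1) for $\Gamma^+$.

In the non-cocompact case this is Theorem~\ref{thm:main}. In the cocompact case, Kahn and Markovic~\cite{KM15} provide finite covers related by quasiconformal maps with dilatation arbitrarily close to one. The Douady--Earle extensions~\cite{DE86} of their boundary values are equivariant, and have bilipschitz constants arbitrarily close to one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:higher}]
Take $\Gamma:=\Gamma_1'$. Conjugation by a $(1+\epsilon)$-bilipschitz map preserves the cusp subgroups, and changes translation lengths by a factor of at most $1+\epsilon$.

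(1): The group $\Gamma_0$ is free, so it lifts to $\SL(2,\Zb)$. Let $\rho$ be the composition of conjugation by $f_1$, this lift, and the $(d-1)$-st symmetric power. Then $\ell_k(\rho(\gamma))=\ell(f_1\gamma f_1^{-1})$. The restriction of the symmetric power to a geometrically finite Fuchsian group is relatively $\Psf_k$-Anosov for every $k$, see~\cite{CZZ22}. So the same holds for $\rho$.

(2): Let $\rho_i$ be conjugation by $f_i^{-1}\circ f_1$, and let $\xi_i$ be the induced homeomorphism of the circle. Then $(\xi_1,\dots,\xi_n)$ is continuous, equivariant, transverse and strongly dynamics-preserving, since these properties can be checked in each factor. The Zariski closure of the image projects onto each factor. If it is a proper subgroup, then Goursat's lemma shows that two of the $\rho_i$ differ by an automorphism of $\PSL(2,\Rb)$ on a finite-index subgroup. The corresponding lattices are then commensurable up to conjugacy in $\PGL(2,\Rb)$.
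\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:H1}}\label{app}

Sufficiently close frames have a common adjacent vertex in $\Kc$. Since $\Gsf$ is connected, so is $\Kc$. Over $\Rb$ cohomology is dual to homology, so it remains to show that every real $1$-cocycle $\omega$ on $\Kc$ is a coboundary. No continuity of $\omega$ is assumed.

The ordered edges of $\Kc$ form an open set $\mathcal{E}\subset\Gsf\times\Gsf$. Projection to either factor makes $\mathcal E$ a bundle over $\Gsf$ with fiber homeomorphic to $\Rb^3$, so $\mathcal E$ is connected. Each point of $\mathcal E$ has a product neighborhood $O\times O'\subset\mathcal E$ for which a single vertex $C$ is adjacent to every frame in $O\cup O'$. On this neighborhood
\begin{equation}\label{eq:split}
\omega(A,B)=\omega(C,B)-\omega(C,A).
\end{equation}

For an edge $(A,B)$, consider the germ of $\omega(A,\cdot)$ at $B$, modulo constants. By Equation~\eqref{eq:split} it is locally constant in $A$. Since the fibers of $\mathcal E$ are connected, it does not depend on $A$. So we obtain locally defined functions on $\Gsf$ whose differences are locally constant. On the universal cover $\widetilde\Gsf$ they combine, after adding constants, into a single function $F$. If $\zeta$ is the positive generator of the deck group, then $F\circ\zeta-F$ is a constant $h$.

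The map $A\mapsto[Ae_1]$ lifts to a map from $\widetilde\Gsf$ to the universal cover of the circle. Given $(A,B)\in\mathcal E$ and a lift $\tilde A$ of $A$, let $\tilde B$ be the lift of $B$ whose image lies between those of $\tilde A$ and $\zeta\tilde A$. The quantity
$$
\omega(A,B)-F(\tilde B)+F(\tilde A)
$$
does not depend on the choice of $\tilde A$. By Equation~\eqref{eq:split} it is locally constant on $\mathcal E$, so it is a constant $h'$.

Summing $\omega$ along the closed path $A,B,A$ gives $h+2h'=0$. Summing it around a positively oriented triangle gives $h+3h'=0$. So $h=h'=0$. Hence $F$ descends to $\Gsf$, and $\omega$ is its coboundary. \qed

\begin{thebibliography}{BNRW20}

\bibitem[BNRW20]{BNRW20}
Claire Burrin, Amos Nevo, Ren\'e R\"uhr, and Barak Weiss.
\newblock Effective counting for discrete lattice orbits in the plane via {E}isenstein series.
\newblock {\em Enseign. Math.}, 66:259--304, 2020.

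\bibitem[Bow09]{Bow09}
Lewis Bowen.
\newblock Free groups in lattices.
\newblock {\em Geom. Topol.}, 13:3021--3054, 2009.

\bibitem[Cal09]{Cal09}
Danny Calegari.
\newblock {\em scl}, volume~20 of {\em MSJ Memoirs}.
\newblock Mathematical Society of Japan, Tokyo, 2009.

\bibitem[CZZ22]{CZZ22}
Richard Canary, Tengren Zhang, and Andrew Zimmer.
\newblock Cusped {H}itchin representations and {A}nosov representations of geometrically finite {F}uchsian groups.
\newblock {\em Adv. Math.}, 404:108439, 2022.

\bibitem[DE86]{DE86}
Adrien Douady and Clifford~J. Earle.
\newblock Conformally natural extension of homeomorphisms of the circle.
\newblock {\em Acta Math.}, 157:23--48, 1986.

\bibitem[Ehr70]{Ehr70}
Leon Ehrenpreis.
\newblock Cohomology with bounds.
\newblock In {\em Symposia Mathematica, Vol.\ IV}, pages 389--395. Academic Press, London, 1970.

\bibitem[GW12]{GW12}
Olivier Guichard and Anna Wienhard.
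\newblock Anosov representations: domains of discontinuity and applications.
\newblock {\em Invent. Math.}, 190:357--438, 2012.

\bibitem[KL23]{KL23}
Michael Kapovich and Bernhard Leeb.
\newblock Relativizing characterizations of {A}nosov subgroups, {I}.
\newblock {\em Groups Geom. Dyn.}, 17:1005--1071, 2023.

\bibitem[KLM24]{KLM24}
Jeremy Kahn, Fran\c{c}ois Labourie, and Shahar Mozes.
\newblock Surface groups in uniform lattices of some semi-simple groups.
\newblock {\em Acta Math.}, 232:79--220, 2024.

\bibitem[KM08]{KM08}
Jeremy Kahn and Vladimir Markovic.
\newblock Random ideal triangulations and the {W}eil--{P}etersson distance between finite degree covers of punctured {R}iemann surfaces.
\newblock arXiv:0806.2304, 2008.

\bibitem[KM15]{KM15}
Jeremy Kahn and Vladimir Markovic.
\newblock The good pants homology and the {E}hrenpreis conjecture.
\newblock {\em Ann. of Math. (2)}, 182:1--72, 2015.

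\bibitem[KW21]{KW21}
Jeremy Kahn and Alex Wright.
\newblock Nearly {F}uchsian surface subgroups of finite covolume {K}leinian groups.
\newblock {\em Duke Math. J.}, 170:503--573, 2021.

\bibitem[Lab06]{Lab06}
Fran\c{c}ois Labourie.
\newblock Anosov flows, surface groups and curves in projective space.
\newblock {\em Invent. Math.}, 165:51--114, 2006.

\bibitem[LY26]{LY26}
Qiliang Luo and Chenglong Yu.
\newblock Genus two surface subgroups in uniform lattices of $\mathrm{PSL}_n(\mathbb{R})$.
\newblock arXiv:2612.11594, 2026.

\bibitem[Pen87]{Pen87}
Robert~C. Penner.
\newblock The decorated {T}eichm\"uller space of punctured surfaces.
\newblock {\em Comm. Math. Phys.}, 113:299--339, 1987.

\bibitem[P\v{S}08]{PS08}
Robert~C. Penner and Dragomir \v{S}ari\'c.
\newblock Teichm\"uller theory of the punctured solenoid.
\newblock {\em Geom. Dedicata}, 132:179--212, 2008.

\bibitem[Vee98]{Vee98}
William~A. Veech.
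\newblock Siegel measures.
\newblock {\em Ann. of Math. (2)}, 148:895--944, 1998.

\bibitem[Zhu21]{Zhu21}
Feng Zhu.
\newblock Relatively dominated representations.
\newblock {\em Ann. Inst. Fourier (Grenoble)}, 71:2169--2235, 2021.

\bibitem[ZZ22a]{ZZ22a}
Feng Zhu and Andrew Zimmer.
\newblock Relatively {A}nosov representations via flows {I}: theory.
\newblock arXiv:2207.14737, 2022.

\bibitem[ZZ22b]{ZZ22b}
Feng Zhu and Andrew Zimmer.
\newblock Relatively {A}nosov representations via flows {II}: examples.
\newblock arXiv:2207.14738, 2022.

\end{thebibliography}

\end{document}
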